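\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\epsilon}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}

\begin{document}
\title[Ackermann-type lower bounds for affine-invariant testing]{Ackermann-type lower bounds for testing locally characterized affine-invariant properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhattacharyya, Fischer, Hatami, Hatami and Lovett proved that every locally characterized affine-invariant property of functions on $\F_p^n$ can be tested with a number of queries independent of $n$. Their proof, through an induced arithmetic removal lemma, gives no explicit dependence on the distance parameter $\e$. For the corresponding theorem about graphs, Conlon and Fox obtained a bound of tower type. In this paper we show that the arithmetic theorem admits no primitive recursive bound. For every prime $p$ and every $k\geq 3$, we construct a locally characterized affine-invariant property of Boolean functions whose query complexity is at least the $k$th Ackermann function of $1/\e$, even for adaptive testers with two-sided error. The same lower bound holds for the removal lemma.

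The construction uses a partition resembling those in the cylinder arithmetic regularity lemma of Sheats and Terry. Step 1 builds one polynomial of bounded degree which restricts to new linear forms on atoms of a very long chain of linear factors. Step 2 colors a cylinder partition so that each level of the chain determines the next through configurations of bounded size. Step 3 replaces colors by bits. Step 4 shows that a repair of the resulting function has to follow the entire chain, while a tester cannot detect whether its last level is present.
\end{abstract}
\maketitle

\section{Introduction}

Regularity methods have produced very general theorems in property testing, usually with enormous constants. It is a recurring problem to decide whether these constants belong to the theorem or only to its proof. We address this problem for affine-invariant properties of functions on $\F_p^n$. Below we review the two lines of work which lead to our result. Wider accounts can be found in the surveys \cite{Bh,HHL}.

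\subsection{Affine-invariant properties}

Fix a prime $p$. A \emph{property} is a family $\calP$ of functions $g:\F_p^n\to\{0,1\}$, where $n$ is allowed to vary. A function on $\F_p^n$ is \emph{$\e$-far} from $\calP$ if it differs at more than $\e p^n$ points from every member of $\calP$ with the same domain. An \emph{$\e$-tester} is a randomized algorithm which queries values of $g$, possibly adaptively, accepts members of $\calP$ with probability at least $2/3$, and rejects $\e$-far functions with probability at least $2/3$.

\begin{definition}[Local characterization]\label{def:local}
A property $\calP$ is \emph{$K$-locally characterized} if for all $n$ and all $g:\F_p^n\to\{0,1\}$,
$$
g\in\calP\quad\Longleftrightarrow\quad g\circ\Phi\in\calP\text{ for every affine map }\Phi:\F_p^K\to\F_p^n.
$$
\end{definition}

Such a property is closed under composition with arbitrary affine maps. In particular it is affine-invariant, and it makes sense for functions on any finite vector space over $\F_p$. In combinatorial language, it is defined by forbidding finitely many induced affine patterns.

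The first examples to be studied were linearity \cite{BLR} and having low degree \cite{AKKLR}. Kaufman and Sudan \cite{KS} explained these results through invariance, for properties which are also closed under linear combinations. Green's arithmetic removal lemma \cite{Green} supplied examples of a different kind. Bhattacharyya, Grigorescu and Shapira \cite{BGS} then treated induced patterns of complexity $1$ over $\F_2$, and Bhattacharyya, Fischer and Lovett \cite{BFL} treated affine patterns of complexity less than $p$. This work culminated in the following theorem.

\begin{theorem}[Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL}]\label{thm:BFHHL}
For every $K$-locally characterized property $\calP$ and every $\e>0$ there is $\delta>0$ such that the following holds. If $g:\F_p^n\to\{0,1\}$ is $\e$-far from $\calP$, then $g\circ\Phi\notin\calP$ for at least a $\delta$-fraction of the affine maps $\Phi:\F_p^K\to\F_p^n$. In particular, $\calP$ has an $\e$-tester making $O(p^K/\delta)$ queries.
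\end{theorem}

Theorem \ref{thm:BFHHL} was extended to distance estimation by Hatami and Lovett \cite{HL}. Linear-invariant versions were proved by Fox, Tidor and Zhao \cite{FTZ} in complexity $1$, and by Tidor and Zhao \cite{TZ} in general.

The quantitative side of Theorem \ref{thm:BFHHL} has remained open. One obstacle is the inverse theorem for the Gowers norms, for which quasipolynomial bounds are now known in high characteristic \cite{Mil}. Another is the regularization of polynomial factors, introduced in \cite{GT}, whose bounds climb the Ackermann hierarchy as the degree grows. The lower bounds in the literature are much smaller. Bhattacharyya and Xie \cite{BX} gave polynomial lower bounds for triangle-freeness, and Fox and Lov\'asz \cite{FL} proved that the removal lemma for that property is polynomial and determined its exponent. We are not aware of a published superpolynomial lower bound for any fixed locally characterized property over a fixed prime field.

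\subsection{Cylinder regularity}

The graph analogue of Theorem \ref{thm:BFHHL} is the induced removal lemma of Alon, Fischer, Krivelevich and Szegedy \cite{AFKS}, whose original proof gave a wowzer-type bound. Conlon and Fox \cite{CF} reduced this to a tower of height polynomial in $1/\e$, using the cylinder regularity lemma of Duke, Lefmann and R\"odl \cite{DLR}. It matters here that only finitely many graphs are forbidden, since for infinite families the dependence on $\e$ can be arbitrarily bad \cite{AS}.

Gishboliner, Shapira and Wigderson \cite{GSW} developed cylinder regularity for $3$-uniform hypergraphs. Sheats and Terry \cite{ST} then brought it to quadratic Fourier analysis, in order to study sets of bounded $\mathrm{VC}_2$-dimension. Their key idea is to partition $\F_p^n$ into atoms of \emph{different} factors, so that a form found on one atom is added only to the factor of that atom. Each factor arises from a chain of additions and deletions, where a deletion exchanges a quadratic form of low rank for new linear forms. The expensive passage to a common refinement is made only once, at the end. In view of \cite{CF}, one might hope that this idea gives a positive answer to the following question.

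\begin{question}\label{q:main}
Does Theorem \ref{thm:BFHHL} hold with $1/\delta$ bounded by a tower of height polynomial in $1/\e$? Is there at least a primitive recursive bound on $1/\delta$, or on the number of queries needed for testing?
\end{question}

\subsection{Ackermann-type lower bounds and main results}

We answer all parts of Question \ref{q:main} in the negative. Define functions on the positive integers by
$$
\Ack_0(x)=x+1\quad\text{and}\quad\Ack_{k+1}(x)=\Ack_k^{(x)}(x),
$$
where the superscript denotes iteration. Thus $\Ack_1(x)=2x$ and $\Ack_2(x)=x2^x$, while $\Ack_3$ is of tower type and $\Ack_4$ is of wowzer type.

\begin{theorem}\label{thm:main}
For every prime $p$ and every integer $k\geq3$, there are an integer $K$ and a $K$-locally characterized property $\calP$ such that the following hold for all sufficiently small $\e>0$ and all $n$ sufficiently large in terms of $\e$.
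\begin{enumerate}
\item There is a function $F:\F_p^n\to\{0,1\}$ which is $\e$-far from $\calP$, although the fraction of affine maps $\Phi:\F_p^K\to\F_p^n$ with $F\circ\Phi\notin\calP$ is at most $1/\Ack_k(\lceil1/\e\rceil)$.
\item Every $\e$-tester for $\calP$ on $\F_p^n$ makes at least $\Ack_k(\lceil1/\e\rceil)$ queries in the worst case.
\end{enumerate}
\end{theorem}

The property in Theorem \ref{thm:main} does not depend on $\e$, and part (2) allows both adaptivity and two-sided error.

\begin{corollary}\label{cor:main}
Fix a prime $p$. No primitive recursive function of $K$ and $\lceil1/\e\rceil$ bounds $1/\delta$ in Theorem \ref{thm:BFHHL}. No such function bounds the number of queries needed to $\e$-test all $K$-locally characterized properties.
\end{corollary}

Our proof exploits the gap between a cylinder partition and its common refinement; a similar gap is the source of the savings in \cite{ST}. We build a partition into atoms of distinct linear factors, in which nearly all points lie in atoms of small complexity. We then use local constraints to force any repair of our function to respect all of these factors simultaneously. The argument has four steps.

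\vspace{2mm}

\noindent{\bf Step 1:} Use a counter with $r$ pointers to produce a chain of $\Ack_r(m)$ linear factors, where $m$ is of order $\log(1/\e)$. Construct a polynomial map of degree $r+1$ which, on suitable atoms of each factor past the $m$th, equals the linear forms needed for the next factor.

\vspace{2mm}

\noindent{\bf Step 2:} Color the cylinder partition so that it records the state of the counter. Show that the colors at one level, together with the polynomial, determine the colors at the next level through configurations of bounded dimension.

\vspace{2mm}

\noindent{\bf Step 3:} Encode the colors by bits, in a way which can be decoded after an unknown affine change of coordinates.

\vspace{2mm}

\noindent{\bf Step 4:} Forbid the halting state of the counter, which occurs on a minute part of the space. A repair costing at most $\e$ can change neither the polynomial nor the first $m+1$ levels. By Step 2 it must then reproduce the halting state.

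\vspace{2mm}

Parts of our construction resemble the atoms of distinct factors and the chains of deletions in \cite{ST}. No theorem of that paper is needed. Several ingredients are classical. The counter is the usual lexicographic example of a long bad sequence for Dickson's lemma (see \cite{Mc,FFSS}). The rigidity of the first levels is proved by self-correction in the manner of \cite{BLR,AKKLR}. The idea of making local rules carry out a computation goes back to work on tilings \cite{Berger}. The new difficulty is that a local test sees an arbitrary affine image of a small space, and has no access to coordinates. We overcome this in Section \ref{sec:cylinder}, by showing that the colors on a suitable configuration certify its position relative to the chain of factors.

We close with two limitations. Our properties are built for the purpose, and the theorem does not give lower bounds for particular familiar properties. Also, we do not prove a matching upper bound, so the level of the Ackermann hierarchy required for a given $K$ remains undetermined.

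\subsection{Notation}

Throughout, $p$ is a prime, possibly $2$, and all vector spaces are finite and over $\F_p$. We write $[n]=\{1,\ldots,n\}$. The \emph{density} of a subset of a finite set is the fraction of elements which it contains. From now on we fix an integer $r\geq2$ and put
$$
b=2r\quad\text{and}\quad B=\F_p^b.
$$
The coordinates of $\beta\in B$ are written $\beta(\sigma,j)$, where $\sigma\in[2]$ and $j\in[r]$. Note that $p^b\geq16$.

\subsection{Outline}

Section \ref{sec:prelim} contains standard facts and defines our linear factors. Section \ref{sec:counter} constructs the counter and the polynomial. In Section \ref{sec:cylinder} we define the coloring and prove that it propagates from level to level. Section \ref{sec:bits} gives the encoding by bits, and Section \ref{sec:sumup} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}. A routine counting lemma is postponed to the appendix.

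\section{Preliminaries}\label{sec:prelim}

In this section we record what we need about the Ackermann hierarchy and about polynomials. We then describe the partition on which the construction is based.

\subsection{Standard facts}

For $x\geq1$, the quantity $\Ack_k(x)$ exceeds $x$, is increasing in $x$, and is nondecreasing in $k$. For $k\geq3$ and $x\geq2$, it follows that
\begin{equation}\label{eq:ack}
\Ack_k(x)\geq\Ack_2(\Ack_2(x))\geq2^{2^x}.
\end{equation}
The next fact is used only for Corollary \ref{cor:main}. See \cite{FFSS} and the references there.

\begin{fact}\label{fact:pr}
For every primitive recursive function $\Theta$ of two variables, there is $k$ such that $\Theta(x,y)<\Ack_k(\max\{x,y\})$ whenever $\max\{x,y\}$ is sufficiently large.
\end{fact}

A map between vector spaces is \emph{polynomial of degree at most $d$} if each of its coordinates is.

\begin{fact}\label{fact:poly}
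Let $Q$ be a polynomial map of degree at most $d$ on a vector space $V$. For all $y,h_1,\ldots,h_{d+1}\in V$,
$$
\sum_{\omega\in\{0,1\}^{d+1}}(-1)^{\omega_1+\cdots+\omega_{d+1}}Q(y+\omega_1h_1+\cdots+\omega_{d+1}h_{d+1})=0.
$$
If $Q$ is not identically zero, then it is nonzero on a set of density at least $2^{-d-1}$.
\end{fact}

\begin{proof}
The identity holds because taking a difference lowers the degree. If $Q(y)\neq0$, then for all $h_1,\ldots,h_{d+1}$ some term with $\omega\neq0$ is nonzero. When the $h_i$ are uniformly random, each such term is evaluated at a uniformly random point, so the second statement follows from the union bound.
\end{proof}

We will also use that a proper affine subspace has density at most $1/2$. Hence a set of density greater than $1/2$ affinely spans the whole space.

\subsection{Linear factors and cells}

Let $G=B^T$. We write its elements as $x=(x_1,\ldots,x_T)$ and call $x_t\in B$ the \emph{block} of $x$ at \emph{position} $t$. Let $\calL_t$ be the linear factor consisting of the coordinates in the first $t$ blocks. Its \emph{atoms} are the cosets of
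$$
H_t=\{x\in G:x_1=\cdots=x_t=0\},
$$
and each has density $p^{-bt}$. For $J\subseteq[T]$, let $\iota_J:B^J\to G$ be the inclusion which puts zeros at the positions outside $J$.

\begin{definition}[Types and cells]
Suppose $x\in G$ has at least two nonzero blocks, and let $i<t$ be the positions of the first two. We say that $x$ has \emph{type} $(i,t)$, \emph{level} $t$, and \emph{leading blocks} $(x_i,x_t)$. A \emph{cell} is the set of all points with a given type and given leading blocks.
\end{definition}

A cell of level $t$ is an atom of $\calL_t$. The points with fewer than two nonzero blocks, taken as singletons, are atoms of $\calL_T$. Together these sets partition $G$ into atoms of distinct factors, as in the cylinder partitions of \cite{ST}.

\section{Counters and addresses}\label{sec:counter}

In this section we carry out Step 1. We first define the counter and compute its running time. We then attach a polynomial map to it.

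\subsection{The counter}

\begin{definition}\label{def:counter}
Let $m\geq2$. Define vectors $a(t)=(a_1(t),\ldots,a_r(t))$ for $t=m+1,m+2,\ldots$ as follows. Start with $a(m+1)=(m,\ldots,m)$. If $a(t)=(1,\ldots,1)$, stop and put $T=t$. Otherwise, let $j$ be the largest index with $a_j(t)>1$, and put
$$
a(t+1)=(a_1(t),\ldots,a_{j-1}(t),\,a_j(t)-1,\,t,\ldots,t).
$$
We call $a_1(t),\ldots,a_r(t)$ the \emph{pointers} at time $t$.
\end{definition}

By induction, $1\leq a_j(t)\leq t-1$ for all $j$ and $t$. The vectors $a(t)$ decrease strictly in the lexicographic order.

\begin{lemma}\label{lem:counter}
The counter stops at $T=\Ack_r(m)$. Moreover, $T=2L$ for an integer $L\geq m+1$, all pointers at all times are at most $L$, and
\begin{equation}\label{eq:last}
a(t)=(1,\ldots,1,2L+1-t)\quad\text{for }L+1\leq t\leq2L.
\end{equation}
\end{lemma}

\begin{proof}
We prove the following by induction on $0\leq j\leq r$. If the last $j$ pointers all equal $s$ at time $s+1$, then at time $\Ack_j(s)$ they all equal $1$, and the other pointers have not moved. This is trivial for $j=0$.

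Suppose it holds for $j<r$, and that the last $j+1$ pointers equal $s$ at time $s+1$. Put $s_v=\Ack_j^{(v)}(s)$. At time $s_1$, the last $j$ pointers equal $1$ and pointer $r-j$ equals $s$. Assume that $v<s$, and that at time $s_v$ the last $j$ pointers equal $1$ and pointer $r-j$ equals $s-v+1$. The next step lowers pointer $r-j$ by one and sets the last $j$ pointers to $s_v$. By the induction hypothesis, these equal $1$ again at time $s_{v+1}$. Hence the last $j+1$ pointers equal $1$ at time $\Ack_j^{(s)}(s)=\Ack_{j+1}(s)$, and no earlier pointer has moved. The case $j=r$, $s=m$ gives $T=\Ack_r(m)$.

Let $L+1$ be the first time at which the first $r-1$ pointers all equal $1$. Since $r,m\geq2$, we have $L\geq m+1$. The step from time $L$ to time $L+1$ lowered one of those pointers, so $a_r(L+1)=L$. From then on only the last pointer moves. This gives \eqref{eq:last} and $T=2L$. Up to time $L+1$, the bound on the pointers follows from $a_j(t)\leq t-1$.
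\end{proof}

\subsection{The address polynomial}

\begin{definition}\label{def:P}
Given $m\geq2$, let $T=\Ack_r(m)$ and $G=B^T$. For $\sigma\in[2]$, define $P_\sigma:G\to B$ by
$$
P_\sigma(x)=\sum_{t=m+1}^{T-1}M_{\sigma,t}(x)\,x_{t+1},\quad\text{where}\quad M_{\sigma,t}(x)=\prod_{j=1}^rx_{a_j(t)}(\sigma,j).
$$
We write $P=(P_1,P_2)$. This is a polynomial map of degree at most $r+1$.
\end{definition}

To see the relation with \cite[Section 4]{ST}, consider a stretch of time in which the last pointer runs from $s$ down to $1$, starting at time $s+1$. It contributes to $P_\sigma$ a fixed monomial times
$$
\sum_{i=2}^{s}x_i(\sigma,r)\,x_{2s+2-i}.
$$
The coordinates of this sum are quadratic forms vanishing on $H_s$. Deleting them in favor of the linear forms on which they depend roughly doubles the number of blocks in the factor. The other pointers arrange such deletions into nested chains.

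The next lemma says that on certain atoms of $\calL_t$, the polynomial reveals the forms which extend $\calL_t$ to $\calL_{t+1}$.

\begin{lemma}\label{lem:address}
Let $m+1\leq t\leq T-1$ and $\sigma\in[2]$. Suppose $x\in G$ satisfies
$$
x_i(\sigma,j)=\begin{cases}1&\text{if }i=a_j(t),\\0&\text{otherwise,}\end{cases}
$$
for all $i\in[t]$ and $j\in[r]$. Then $P_\sigma(x)=x_{t+1}$.
\end{lemma}

\begin{proof}
We have $M_{\sigma,t}(x)=1$. Let $s\neq t$ be another time, and let $j$ be the first index with $a_j(s)\neq a_j(t)$. If $s<t$, then $a_j(s)<s<t$. If $s>t$, then $a_j(s)<a_j(t)<t$, because the vectors decrease lexicographically. In both cases $x_{a_j(s)}(\sigma,j)=0$, so $M_{\sigma,s}(x)=0$.
\end{proof}

\section{Coloring the cylinder partition}\label{sec:cylinder}

In this section we carry out Step 2. After defining the coloring, we show that it certifies certain configurations, which we call frames. We then show that a frame determines colors one level further along the chain.

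\subsection{The coloring}

\begin{definition}\label{def:model}
Let $m\geq2$, and use the notation of Section \ref{sec:counter}. For $1\leq i<t\leq T$, let $\tau(i,t)\in\{0,1\}^{r+2}$ record which of the following statements are true.
\begin{itemize}
\item $i=1$.
\item $t=i+1$.
\item $t\geq m+1$ and $a_j(t)=i$ (one statement for each $j\in[r]$).
\end{itemize}
If $x\in G$ has type $(i,t)$, put $\chi(x)=(x_i,x_t,\tau(i,t))$. If $x$ has fewer than two nonzero blocks, put $\chi(x)=*$. The \emph{model with parameter $m$} is the function $f=(P,\chi)$. Its \emph{halting set} $Z$ is the set of points of type $(1,T)$.
\end{definition}

All models take values in the same finite set $\Sigma=\Sigma_1\times\Sigma_2$, where
$$
\Sigma_1=B^2\quad\text{and}\quad\Sigma_2=\big((B\setminus\{0\})^2\times\{0,1\}^{r+2}\big)\cup\{*\}.
$$
Membership in $Z$ can be read from $\chi$ by a rule which does not depend on $m$. Indeed, $(i,t)=(1,T)$ exactly when $i=1$ and all $r$ of the pointer statements are true.

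We will often compare two models, with parameters $m$ and $m'$. The objects belonging to the second are written $T'$, $G'$, $a'$, $P'$, $\tau'$, $\chi'$, $f'$ and $Z'$.

\subsection{Frames}

Our configurations depend on an auxiliary variable $u$, ranging over a vector space $E$. This variable is needed only for the encoding by bits, and on a first reading one may take $E=\{0\}$.

\begin{definition}[Frames]\label{def:frame}
Let $J$ be a finite ordered set with $|J|\geq2$. An affine map $\phi:E\times B^J\to B^T$ is a \emph{frame} if there is a strictly increasing \emph{position map} $\nu:J\to[T]$ such that for all $(u,w)$,
\begin{itemize}
\item $\phi(u,w)_{\nu(s)}=w_s$ for every $s\in J$, and
\item $\phi(u,w)_i=0$ for every $i\leq\max\nu(J)$ with $i\notin\nu(J)$.
\end{itemize}
An affine map on $B^J$ is a frame if this holds with $E=\{0\}$.
\end{definition}

No condition is imposed on the blocks after $\max\nu(J)$. Although $\chi$ does not record the type of a point, frames can be recognized from their colors.

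\begin{lemma}\label{lem:two}
Let $\phi:E\times B^2\to B^T$ be affine. Let $U\subseteq E\times(B\setminus\{0\})^2$ have density greater than $3/4$ in $E\times B^2$. If $\phi(u,w)$ has leading blocks $(w_1,w_2)$ for all $(u,w)\in U$, then $\phi$ is a frame.
\end{lemma}

\begin{proof}
Let $s\in[2]$, and let $\alpha:E\times B^2\to B$ be an affine map with $\alpha(u,w)\in\{0,w_s\}$ for all $(u,w)\in U$. We claim that $\alpha$ is identically $0$ or identically $w_s$. If not, the zero sets of $\alpha$ and $\alpha-w_s$ each have density at most $1/2$. The linear parts of these two maps differ by a map of rank $b\geq4$. So one of them has rank at least $2$, and the corresponding zero set has density at most $1/4$. The two zero sets therefore cannot cover $U$, which proves the claim.

Let $i$ be the first position at which the block of $\phi$ is not identically zero. For $(u,w)\in U$, the block $\phi(u,w)_i$ is either zero or the first nonzero block of $\phi(u,w)$. By the claim, it is identically $w_1$. Since $\phi(u,w)$ has a second nonzero block when $(u,w)\in U$, there is a first position $t>i$ at which the block of $\phi$ is not identically zero. On $U$ we have $w_1\neq0$, so $\phi(u,w)_t$ is either zero or the second nonzero block. By the claim, it is identically $w_2$. Thus $\phi$ is a frame with positions $i$ and $t$.
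\end{proof}

\begin{lemma}\label{lem:many}
Let $\phi:E\times B^J\to B^T$ be affine, where $|J|\geq2$. Suppose that for all $s<v$ in $J$, the restriction of $\phi$ to $E\times B^{\{s,v\}}$, obtained by setting the other blocks of $w$ to zero, is a frame. Then $\phi$ is a frame.
\end{lemma}

\begin{proof}
Write $\phi(u,w)=\phi(u,0)+\sum_{s\in J}\Lambda_s(w_s)$, where each $\Lambda_s:B\to B^T$ is linear. Let $\nu(s)$ be the first position at which $\Lambda_s$ is not identically zero. The frame associated to $s<v$ must have positions $\nu(s)$ and $\nu(v)$, so $\nu$ is well defined and strictly increasing. Now take $v=\max J$ and let $s$ vary. We find that $\phi(u,0)\in H_{\nu(v)}$ for all $u$, and that
$$
\Lambda_s(\beta)-\iota_{\{\nu(s)\}}(\beta)\in H_{\nu(v)}
$$
for all $\beta\in B$ and all $s\in J$, including $s=v$. Hence $\phi$ is a frame.
\end{proof}

\subsection{Passing to the next level}

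If a frame contains the current pointers, then its next block can be computed from values of $P$ on the frame. The two polynomials $P_1$ and $P_2$ were introduced for this purpose.

\begin{lemma}\label{lem:read}
Let $\phi:E\times B^J\to G$ be a frame in the model with parameter $m$, with position map $\nu$. Put $t=\max\nu(J)$. Suppose that $m+1\leq t\leq T-1$, and that $s_1,\ldots,s_r\in J$ satisfy $\nu(s_j)=a_j(t)$ for all $j$.

Define $z\in B^J$ by letting $z_s(\sigma,j)$ be $1$ if $s=s_j$ and $0$ otherwise. For $w\in B^J$ and $\sigma\in[2]$, let $w^{[\sigma]}$ agree with $z$ in the coordinates $(\sigma,1),\ldots,(\sigma,r)$ of every block, and with $w$ in all other coordinates. Then for all $(u,w)$,
\begin{equation}\label{eq:read}
\phi(u,w)_{t+1}=P_1(\phi(u,w^{[1]}))+P_2(\phi(u,w^{[2]}))-P_1(\phi(u,z)).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:address}, the three values on the right are the blocks at position $t+1$ of $\phi(u,w^{[1]})$, $\phi(u,w^{[2]})$ and $\phi(u,z)$. Since $w=w^{[1]}+w^{[2]}-z$ and $\phi$ is affine, \eqref{eq:read} follows.
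\end{proof}

We now associate a frame to each point of high level. Suppose $y\in G$ has type $(i,t+1)$, where $t\geq m+1$. Put
$$
J=\{i,t,a_1(t),\ldots,a_r(t)\},
$$
so that $2\leq|J|\leq r+2$ and $\max J=t$. Let $w^*\in B^J$ have block $y_i$ at $i$ and zeros elsewhere. Then $y-\iota_J(w^*)\in H_t$, so
\begin{equation}\label{eq:frame}
\phi(w)=y+\iota_J(w-w^*)
\end{equation}
is a frame whose position map is the inclusion of $J$, and $\phi(w^*)=y$. If $w$ has at least two nonzero blocks, then $\phi(w)$ has level at most $t$. The main result of this section says that the color of $y$ is forced by $P$ and the colors of these points, wherever the same pattern occurs in any model.

\begin{proposition}\label{prop:next}
Let $y$, $J$, $w^*$ and $\phi$ be as above. Let $\phi':E\times B^J\to G'$ be an affine map into the domain of a second model. Suppose the following hold.
\begin{enumerate}[(i)]
\item $P'(\phi'(u,w))=P(\phi(w))$ for all $u$ and $w$.
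\item For each $w$ with exactly two nonzero blocks, $\chi'(\phi'(u,w))=\chi(\phi(w))$ for a set of $u\in E$ of density at least $0.99$.
\end{enumerate}
Then $\chi'(\phi'(u,w^*))=\chi(y)$ for every $u\in E$.
\end{proposition}

\begin{proof}
Since $0.99(1-p^{-b})^2>3/4$, assumption (ii) and Lemma \ref{lem:two} show that the restriction of $\phi'$ to any two blocks is a frame. By Lemma \ref{lem:many}, $\phi'$ is a frame. Let $\nu$ be its position map, and put $i'=\nu(i)$ and $t'=\nu(t)$. Using (ii) again, we obtain
\begin{equation}\label{eq:flags}
\tau'(\nu(s),\nu(v))=\tau(s,v)\quad\text{for all }s<v\text{ in }J.
\end{equation}

Apply \eqref{eq:flags} to the pairs $(a_j(t),t)$. It shows that $t'\geq m'+1$, that $a'_j(t')=\nu(a_j(t))$, and that $a'_j(t')=1$ if and only if $a_j(t)=1$. As $t<T$, it follows that $t'<T'$, and that both counters lower the same pointer in their next step. Let $j_0$ be the index of this pointer.

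Lemma \ref{lem:read} now applies to both $\phi$ and $\phi'$, with the same vector $z$. By (i), the right side of \eqref{eq:read} is the same for the two frames. Therefore, for every $u$,
$$
\phi'(u,w^*)_{t'+1}=\phi(w^*)_{t+1}=y_{t+1}\neq0.
$$
Thus $\phi'(u,w^*)$ has type $(i',t'+1)$ and leading blocks $(y_i,y_{t+1})$.

It remains to check that $\tau'(i',t'+1)=\tau(i,t+1)$. If $i<t$, then \eqref{eq:flags} shows that $i=1$ if and only if $i'=1$. If $i=t$, then neither holds, because $|J|\geq2$. Next, $t+1=i+1$ if and only if $t'+1=i'+1$, because $\nu$ is injective. Finally, by Definition \ref{def:counter}, the statement $a_j(t+1)=i$ is equivalent to
$$
\begin{cases}
i=a_j(t)&\text{if }j<j_0,\\
a_{j}(t)=i+1&\text{if }j=j_0,\\
i=t&\text{if }j>j_0,
\end{cases}
$$
and likewise in the second model. The first and third conditions have the same truth value in both models because $\nu$ is injective. The second fails in both models if $i\geq a_j(t)$, because $\nu$ is increasing. If $i<a_j(t)$, it has the same truth value in both by \eqref{eq:flags}.
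\end{proof}

\section{From colors to bits}\label{sec:bits}

In this section we carry out Step 3. We will replace a model $f$ by a Boolean function $(u,x)\mapsto C(u,f(x))$ on $E\times G$, so that each color is represented by a word indexed by $E$. A local test cannot tell in advance which subspaces are the fibers $E\times\{x\}$. We therefore need a code whose words can be recognized along an arbitrary affine copy of $E$. A random code works, because the models have few restrictions to a space of given dimension.

For $c\geq1$, let $\calH_c$ be the set of all functions $f\circ\theta:\F_p^c\to\Sigma$, where $f$ is a model with any parameter $m\geq2$ and $\theta$ is an affine map into its domain. The following estimate is proved in the appendix.

\begin{lemma}\label{lem:count}
We have $\log|\calH_c|=O_{p,r}(c^{r+2})$.
\end{lemma}

For $\alpha\in\Sigma$ we write $\alpha=(\alpha_1,\alpha_2)$ with $\alpha_s\in\Sigma_s$, and similarly $h=(h_1,h_2)$ for $h\in\calH_c$.

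\begin{proposition}\label{prop:code}
There are an integer $c=c(p,r)$, a subset $E_1$ of $E=\F_p^c$, and a function $C:E\times\Sigma\to\{0,1\}$ such that the following hold for all $\alpha\in\Sigma$, all $h\in\calH_c$ and all affine maps $\psi:E\to E$.
\begin{enumerate}[(a)]
\item For each $u\in E_1$, the value $C(u,\alpha)$ depends only on $\alpha_1$.
\item If $C(\psi(u),h(u))=C(u,\alpha)$ for all $u\in E$, then $\psi$ is the identity, and $h(u)=\alpha$ on a set of density at least $0.99$.
\item If $C(u,h(u))=C(u,\alpha)$ for all $u\in E_1$, then $h_1(u)=\alpha_1$ for all $u\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Independently for each $u\in E$, choose $s(u)\in[2]$ uniformly, and then choose a uniformly random function $C_u:\Sigma_{s(u)}\to\{0,1\}$. Put $C(u,\alpha)=C_u(\alpha_{s(u)})$ and $E_1=\{u:s(u)=1\}$. Then (a) holds. We fix $\alpha$, $h$ and $\psi$, and bound the probability of each possible failure.

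Suppose $\psi$ is not the identity. Then it moves at least half of the points of $E$. Form a graph on the moved points by joining $u$ to $\psi(u)$ whenever both are moved. Every subgraph has at most as many edges as vertices, so the graph is $3$-colorable. Hence there is $U\subseteq E$ with $|U|\geq|E|/6$ and $\psi(U)\cap U=\emptyset$. Condition on all choices made outside $U$. For $u\in U$, the bits $C(\psi(u),h(u))$ are now fixed, while the bits $C(u,\alpha)$ are independent and uniform. So the hypothesis of (b) holds with probability at most $2^{-|E|/6}$.

Suppose $\psi$ is the identity, and $h(u)\neq\alpha$ for more than $|E|/100$ values of $u$. Independently for each such $u$, we have $C(u,h(u))\neq C(u,\alpha)$ with probability at least $1/4$. So the hypothesis of (b) holds with probability at most $(3/4)^{|E|/100}$.

Finally, suppose $h_1$ is not identically $\alpha_1$. Since $h_1$ is polynomial of degree at most $r+1$, Fact \ref{fact:poly} shows that it differs from $\alpha_1$ at no fewer than $2^{-r-2}|E|$ points. Independently for each such point $u$, with probability $1/4$ we have $u\in E_1$ and $C(u,h(u))\neq C(u,\alpha)$. So the hypothesis of (c) holds with probability at most $(3/4)^{2^{-r-2}|E|}$.

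All three bounds are at most $\exp(-\gamma p^c)$ for some $\gamma=\gamma(r)>0$. By Lemma \ref{lem:count}, there are only $\exp(O_{p,r}(c^{r+2}))$ triples $(\alpha,h,\psi)$. For large $c$, the union bound finishes the proof.
\end{proof}

\section{Assembling the proof}\label{sec:sumup}

We now define the property and carry out Step 4. Fix $c$, $E$, $E_1$ and $C$ as in Proposition \ref{prop:code}, and put $K=c+b(r+2)$. The \emph{Boolean model} associated to a model $f$ is
$$
F:E\times G\to\{0,1\},\qquad F(u,x)=C(u,f(x)).
$$

\begin{definition}\label{def:property}
A function on $\F_p^K$ is \emph{admissible} if it equals $F'\circ\Phi'$, where $F'$ is the Boolean model with some parameter $m'\geq2$, and $\Phi':\F_p^K\to E\times G'$ is an affine map whose image avoids $E\times Z'$. Let $\calP_r$ consist of all $g:\F_p^n\to\{0,1\}$ such that $g\circ\Phi$ is admissible for every affine map $\Phi:\F_p^K\to\F_p^n$.
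\end{definition}

The admissible functions are closed under composition with affine maps from $\F_p^K$ to itself. Hence they are exactly the members of $\calP_r$ with domain $\F_p^K$, and $\calP_r$ is $K$-locally characterized.

\subsection{Boolean models cannot be repaired}

We begin by translating membership in $\calP_r$ back into a statement about colors.

\begin{lemma}\label{lem:compare}
Let $F$ be the Boolean model with parameter $m$, and let $g:E\times G\to\{0,1\}$ belong to $\calP_r$. Let $W$ be a vector space of dimension at most $b(r+2)$, and let $\phi:W\to G$ be affine. Suppose $U\subseteq W$ has density greater than $1/2$, and $g=F$ on $E\times\phi(U)$.

Then there are a model $f'$ and an affine map $\phi':E\times W\to G'$, with image avoiding $Z'$, such that the following hold.
\begin{enumerate}
\item $g(u,\phi(w))=C(u,f'(\phi'(u,w)))$ for all $u$ and $w$.
\item For each $w\in U$, we have $f'(\phi'(u,w))=f(\phi(w))$ for a set of $u$ of density at least $0.99$.
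\item If $w\in W$ and $g=F$ on $E_1\times\{\phi(w)\}$, then $P'(\phi'(u,w))=P(\phi(w))$ for all $u\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $E\times W$ with a subspace of $\F_p^K$, and extend $(u,w)\mapsto(u,\phi(w))$ to an affine map on $\F_p^K$. Apply Definition \ref{def:property} and restrict back to $E\times W$. We obtain a model $f'$ and an affine map $(\psi,\phi'):E\times W\to E\times G'$ such that the image of $\phi'$ avoids $Z'$ and
$$
g(u,\phi(w))=C(\psi(u,w),f'(\phi'(u,w)))\quad\text{for all }u,w.
$$
For each $w$, the function $u\mapsto f'(\phi'(u,w))$ belongs to $\calH_c$. If $w\in U$, the left side equals $C(u,f(\phi(w)))$. Proposition \ref{prop:code}(b) then gives (2), and also gives $\psi(u,w)=u$ for all $u\in E$ and $w\in U$. Since $U$ affinely spans $W$, this identity holds for all $w\in W$, proving (1). Part (3) follows from (1) and Proposition \ref{prop:code}(c).
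\end{proof}

\begin{proposition}\label{prop:far}
For every $m\geq2$, the Boolean model $F$ with parameter $m$ is $\e_m$-far from $\calP_r$, where
$$
\e_m=p^{-c-b(m+3)}.
$$
\end{proposition}

\begin{proof}
Suppose $g\in\calP_r$ differs from $F$ on a set of density at most $\e_m$. Let $X$ be the set of $x\in G$ such that $g$ and $F$ differ somewhere on $E\times\{x\}$. Then $X$ has density at most $p^{-b(m+3)}$. We reach a contradiction in three stages.

\vspace{2mm}

\noindent{\bf The polynomial.} We first show that $g=F$ on $E_1\times G$. Fix $y\in G$, let $W=\F_p^{r+2}$, and choose an affine map $\phi:W\to G$ uniformly subject to $\phi(0)=y$. For each $w\neq0$, the point $\phi(w)$ is uniform in $G$. Since $p^{r+2}p^{-b(m+3)}<1$, we can fix $\phi$ so that $\phi(W\setminus\{0\})$ avoids $X$.

Apply Lemma \ref{lem:compare} with $U=W\setminus\{0\}$. By part (3), for each $u$ the map
$$
w\mapsto P'(\phi'(u,w))-P(\phi(w))
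$$
vanishes at all $w\neq0$. It is polynomial of degree at most $r+1$, so by Fact \ref{fact:poly} it also vanishes at $0$. Part (1) and Proposition \ref{prop:code}(a) now give $g(u,y)=F(u,y)$ for all $u\in E_1$.

Consequently, in every further application of Lemma \ref{lem:compare} we have
\begin{equation}\label{eq:P}
P'(\phi'(u,w))=P(\phi(w))\quad\text{for all }u\in E\text{ and }w\in W.
\end{equation}

\vspace{2mm}

\noindent{\bf The first levels.} Next we show that $X$ contains no point of level at most $m+1$. Let $y$ have type $(i,t)$ with $t\leq m+1$, and put $w^*=(y_i,y_t)\in B^2$. Choose a uniformly random linear map $\Lambda:B^2\to H_t$, and consider the frame
$$
\phi(w)=y+\iota_{\{i,t\}}(w-w^*)+\Lambda(w-w^*).
$$
For $w\neq w^*$, the point $\phi(w)$ is uniform in a coset of $H_t$. It therefore lies in $X$ with probability at most $p^{bt}p^{-b(m+3)}\leq p^{-2b}$. There are $p^{2b}-1$ such $w$, so we can fix $\Lambda$ for which none of these points lies in $X$.

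Apply Lemma \ref{lem:compare} with $U=B^2\setminus\{w^*\}$. By part (2), the set of $(u,w)\in E\times(B\setminus\{0\})^2$ with
$$
\chi'(\phi'(u,w))=(w_1,w_2,\tau(i,t))
$$
has density at least
$$
0.99\big((1-p^{-b})^2-p^{-2b}\big)\geq0.99\cdot\tfrac78>\tfrac34
$$
in $E\times B^2$. By Lemma \ref{lem:two}, $\phi'$ is a frame, and its positions $i'<t'$ must satisfy $\tau'(i',t')=\tau(i,t)$. Hence $\chi'(\phi'(u,w^*))=\chi(y)$ for all $u$. Together with \eqref{eq:P} and part (1), this shows that $y\notin X$.

\vspace{2mm}

\noindent{\bf The remaining levels.} Suppose $m+1\leq t\leq T-1$, and $X$ contains no point of level at most $t$. Let $y$ have level $t+1$, and let $\phi:B^J\to G$ be the frame \eqref{eq:frame}. Let $U$ be the set of $w\in B^J$ with at least two nonzero blocks. It has density at least $(1-p^{-b})^2>1/2$, and $\phi(U)$ avoids $X$.

Apply Lemma \ref{lem:compare}. By \eqref{eq:P} and part (2), the hypotheses of Proposition \ref{prop:next} hold. Using \eqref{eq:P} once more, we obtain
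\begin{equation}\label{eq:forced}
f'(\phi'(u,w^*))=f(y)\quad\text{for all }u\in E.
\end{equation}
By part (1), $y\notin X$. So $X$ contains no point of level at most $t+1$.

By induction, this argument applies when $t=T-1$ and $y\in Z$. Since membership in the halting set is determined by the color, \eqref{eq:forced} gives $\phi'(u,w^*)\in Z'$. This contradicts the fact that the image of $\phi'$ avoids $Z'$.
\end{proof}

\subsection{The last level is invisible to testers}

Let $\pi:G\to G$ set the last block to zero, and put
$$
F^\circ(u,x)=F(u,\pi(x)).
$$
The image of $\pi$ avoids $Z$, so $F^\circ\in\calP_r$. We show that $F$ and $F^\circ$ have almost the same restrictions to random subspaces of moderate dimension. Recall that $T=2L$.

\begin{lemma}\label{lem:tv}
Let $\Phi:\F_p^q\to E\times G$ be a uniformly random affine map. The total variation distance between $F\circ\Phi$ and $F^\circ\circ\Phi$ is at most
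$$
\eta=p^qLp^{-b(L-1)}+\exp\big(-(L-2)p^{-b(q+1)}\big).
$$
\end{lemma}

\begin{proof}
Write $\Phi=(\psi,\phi)$ and $\phi=(\phi_1,\ldots,\phi_T)$. The maps $\psi,\phi_1,\ldots,\phi_T$ are independent and uniform, so it suffices to compare $f\circ\phi$ with $f\circ\pi\circ\phi$. Consider the following events, which depend only on $\phi_1,\ldots,\phi_L$.
\begin{enumerate}[(i)]
\item For every $v\in\F_p^q$, at least two of $\phi_1(v),\ldots,\phi_L(v)$ are nonzero.
\item There is $i\in\{3,\ldots,L\}$ with $\phi_i=\phi_2$.
\end{enumerate}
Event (i) fails with probability at most $p^qLp^{-b(L-1)}$. There are $p^{b(q+1)}$ affine maps from $\F_p^q$ to $B$, so (ii) fails with probability $(1-p^{-b(q+1)})^{L-2}$. It is therefore enough to fix $\phi_1,\ldots,\phi_L$ satisfying both, and show that the two conditional distributions agree.

By (i), $\chi\circ\phi$ and $\chi\circ\pi\circ\phi$ are the same fixed function. All pointers are at most $L$, so the functions $M_{\sigma,t}\circ\phi$ are also fixed, and are unaffected by $\pi$. Take $i$ as in (ii), and put $s=2L+1-i$, so that $L+1\leq s\leq T-2$. By \eqref{eq:last},
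$$
a(s)=(1,\ldots,1,i)\quad\text{and}\quad a(T-1)=(1,\ldots,1,2).
$$
Thus $M_{\sigma,s}\circ\phi=M_{\sigma,T-1}\circ\phi$ for both values of $\sigma$. Condition further on all the maps $\phi_t$ other than $\phi_{s+1}$ and $\phi_T$. Then $P\circ\phi$ is a function of $\phi_{s+1}+\phi_T$, and $P\circ\pi\circ\phi$ is the same function of $\phi_{s+1}$. Both $\phi_{s+1}+\phi_T$ and $\phi_{s+1}$ are uniformly distributed, so the conditional distributions agree.
\end{proof}

\subsection{Proof of the main theorem}

We first state the bounds in terms of the parameter $m$.

\begin{theorem}\label{thm:precise}
Let $m\geq2$, $T=\Ack_r(m)$, $n\geq c+bT$ and $0<\e\leq p^{-c-b(m+3)}$.
\begin{enumerate}
\item There is a function on $\F_p^n$ which is $\e$-far from $\calP_r$, and whose composition with a uniformly random affine map $\F_p^K\to\F_p^n$ lies outside $\calP_r$ with probability at most $p^{K-b(T-2)}$.
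\item If $m$ is sufficiently large, then every $\e$-tester for $\calP_r$ on $\F_p^n$ makes more than $\frac{1}{2b}\log_p(T/2)-1$ queries in the worst case.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\F_p^n=E\times G\times V$, and regard $F$ and $F^\circ$ as functions which ignore the coordinate in $V$. Then $F^\circ\in\calP_r$. Also, $F$ is $\e$-far from $\calP_r$. Indeed, the restriction of a member of $\calP_r$ to any slice $E\times G\times\{v\}$ belongs to $\calP_r$, so Proposition \ref{prop:far} applies on every slice.

If the image of $\Phi:\F_p^K\to\F_p^n$ avoids $E\times Z\times V$, then $F\circ\Phi$ is admissible. Points of $Z$ have zero blocks at positions $2,\ldots,T-1$, so $Z$ has density at most $p^{-b(T-2)}$. A union bound over $\F_p^K$ proves (1).

For (2), suppose there is a tester making at most $q$ queries, where $p^{b(q+1)}\leq\sqrt L$. Let $\Gamma$ be a uniformly random affine bijection of $\F_p^n$. The tester accepts $F^\circ\circ\Gamma$ with probability at least $2/3$, and $F\circ\Gamma$ with probability at most $1/3$. By fixing its random choices, we obtain a decision tree of depth at most $q$ whose acceptance probabilities on these two random inputs differ by at least $1/3$.

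The tree has at most $2^q$ leaves. Whether a given leaf is reached depends on the values of the input at a fixed set of at most $q$ points. This set lies in the image of an affine injection $\Psi:\F_p^q\to\F_p^n$. The map $\Gamma\circ\Psi$ is a uniformly random affine injection, and so is within total variation distance $p^{q-n}$ of a uniformly random affine map. By Lemma \ref{lem:tv}, the two probabilities of reaching the leaf differ by at most $\eta+2p^{q-n}$. Since $2^q\leq p^q\leq\sqrt L$ and $n\geq L$, we obtain
$$
\frac13\leq2^q(\eta+2p^{q-n})\leq L^22^{-(L-1)}+\sqrt L\exp\Big(-\frac{L-2}{\sqrt L}\Big)+2L\,2^{-L}.
$$
This is false for large $L$. Hence $p^{b(q+1)}>\sqrt L$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $r=k+1$ and $\calP=\calP_r$. Given a small $\e>0$, let $m$ be the largest integer with $\e\leq p^{-c-b(m+3)}$. Then $m\to\infty$ as $\e\to0$. By \eqref{eq:ack}, for sufficiently small $\e$ we have
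$$
\lceil1/\e\rceil\leq p^{c+b(m+4)}\leq\Ack_k(m).
$$
Put $N=\Ack_k(\Ack_k(m))$, so that $N\geq\Ack_k(\lceil1/\e\rceil)$. When $m\geq3$,
$$
T=\Ack_k^{(m)}(m)\geq\Ack_k(N)\geq2^{2^N}.
$$
Thus both $p^{b(T-2)-K}$ and $\frac{1}{2b}\log_p(T/2)-1$ exceed $N$ when $\e$ is sufficiently small. Theorem \ref{thm:precise} now gives both conclusions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose a primitive recursive function $\Theta(K,\lceil1/\e\rceil)$ is a bound of either kind. Choose $k\geq3$ as in Fact \ref{fact:pr}, and take $K$ and $\calP$ from Theorem \ref{thm:main}. For all sufficiently small $\e$ we have $\Theta(K,\lceil1/\e\rceil)<\Ack_k(\lceil1/\e\rceil)$, contradicting that theorem.
\end{proof}

\section{Appendix}

It remains to bound the number of restrictions of the models to a space of dimension $c$.

\begin{proof}[Proof of Lemma \ref{lem:count}]
Let $f=(P,\chi)$ be a model, and let $\theta:\F_p^c\to G$ be affine. The map $P\circ\theta$ has $2b$ coordinates, each a polynomial of degree at most $r+1$ in $c$ variables. So there are at most $p^{2b(c+1)^{r+1}}$ possibilities for it.

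We next show that the image of $\theta$ meets at most $(c+1)^2p^{2b}$ cells. The sets $\theta^{-1}(H_i)$, for $0\leq i\leq T$, form a decreasing chain of affine subspaces of $\F_p^c$, some of which may be empty. Such a chain has at most $c+1$ strict decreases. If $i$ is the first nonzero position of some $\theta(v)$, then $\theta^{-1}(H_i)\neq\theta^{-1}(H_{i-1})$. Hence there are at most $(c+1)p^b$ possibilities for the first nonzero position $i$ together with its block $\beta$. Fix one of them. The sets
$$
\theta^{-1}(\iota_{\{i\}}(\beta)+H_t),\qquad i\leq t\leq T,
$$
again form a decreasing chain of affine subspaces. The same argument leaves at most $(c+1)p^b$ possibilities for the second nonzero position together with its block.

The preimage of a cell is an affine subspace on which $\chi\circ\theta$ is constant, and $\chi\circ\theta$ equals $*$ outside these preimages. Thus $\chi\circ\theta$ is specified by a list of at most $(c+1)^2p^{2b}$ nonempty affine subspaces of $\F_p^c$, each with an element of $\Sigma_2$. There are at most $p^{c(c+1)}$ such subspaces, so the number of lists is $\exp(O_{p,r}(c^4))$. Neither count depends on $m$, and $r+2\geq4$, so the lemma follows.
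\end{proof}

\end{document}
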